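\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,tabularx,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mainthm}{Theorem}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}

\title{Strongly Adapted Distance Functions and\\ Convex Cores of CAT(0) Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every Morse subgroup of a CAT(0) group acts cocompactly on the convex hull of an orbit. Hence quasiconvex subgroups of CAT($-1$) groups are CAT($-1$), and peripheral subgroups of relatively hyperbolic CAT(0) groups are CAT(0). We also prove that every quasiconvex subgroup of a CAT(0) group with isolated flats has a cocompact convex core. The proofs rest on an asymptotic synchronization theorem for distance functions, which holds in any CAT(0) space.
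\end{abstract}

\tableofcontents

\section{Introduction}

Curvature enters group theory in a coarse form and in a fine form. In the coarse theory of {\em hyperbolic groups}, bounded errors are harmless and the natural subgroups are the {\em quasiconvex} ones, which are again hyperbolic. In the fine theory of {\em CAT(0)} and {\em CAT($-1$) groups}, triangles obey an exact inequality, which passes to {\em convex} subsets. To carry it over to a subgroup, one needs a {\em convex core}: a closed convex set on which the subgroup acts cocompactly. Following Swenson \cite{swe}, a subgroup with such a core is called {\em convex}.

The only candidate for a core, up to bounded distance, is the convex hull of an orbit. It is built by joining points with geodesics infinitely many times. Quasiconvexity bounds the error made in one round, but gives no control over the accumulated error. This leads to a basic open problem (see \cite{sah1,sah2} for the question and \cite{hru} for the background).

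\begin{question}\label{q}
Let $G$ act geometrically on a CAT(0) space and let $H\leq G$ be quasiconvex. Is $H$ a CAT(0) group? Is it convex?
\end{question}

The known answers depend on extra structure of the space. In Hadamard manifolds of pinched negative curvature, hulls are controlled by the work of Anderson \cite{and} and Bowditch \cite{bow}, which uses the lower curvature bound. In CAT(0) cube complexes one can cut along hyperplanes. This was done by Haglund \cite{hag} and Sageev-Wise \cite{sw} for hyperbolic and relatively hyperbolic groups, and by Genevois \cite[Proposition 4.2]{gen} for Morse subgroups. Sahattchieve \cite{sah1} treated the standard action of $F_m\times\mathbb{Z}^n$. In a general CAT(0) space, Hruska-Ruane \cite{hr} showed that the vertex groups of a splitting are convex, provided that the edge groups are. As far as we know, Question~\ref{q} has been open even for CAT($-1$) groups. Negative curvature alone does not control hulls: Ancona \cite{anc} and Hummel-Lang-Schroeder \cite{hls} constructed CAT($-1$) spaces in which taking the convex hull creates new points at infinity.

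A similar passage from coarse to exact inequalities occurs in Anosov dynamics. Averaging a norm along the flow turns eventual expansion into immediate expansion \cite{holmes,hps}. Hozoori \cite{hoz} found that a sufficiently long average also makes the variation of the expansion rate negligible, so that the norm satisfies an exact {\em second order} inequality. He calls the process {\em asymptotic synchronization} and the resulting norms {\em strongly adapted}. Convexity is a second order inequality too, and we obtain it by the same strategy.

\vskip0.4cm
\textbf{1.1. The main result:} Recall that a subgroup is {\em Morse} if quasi-geodesics with endpoints in it stay at a distance from it that is bounded in terms of their constants. Precise definitions are given in Section~\ref{s2}.

\begin{mainthm}\label{A}
Let $G$ act geometrically on a CAT(0) space $X$ and let $H\leq G$ be a Morse subgroup. Then $H$ acts cocompactly on the closed convex hull of each of its orbits. In particular, $H$ is a CAT(0) group, and it is a CAT($-1$) group if $X$ is CAT($-1$).
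\end{mainthm}

The core is found in the given space, which need not be smooth, polyhedral or geodesically complete. The subgroup $H$ need not be hyperbolic.

\begin{corollary}\label{c1}
(1) Question~\ref{q} has a positive answer whenever $G$ is hyperbolic. Every quasiconvex subgroup of a CAT($-1$) group is CAT($-1$).

(2) If a CAT(0) group is hyperbolic relative to $P_1,\dots,P_m$, then each $P_i$ is convex, hence CAT(0). More generally, this holds for every hyperbolically embedded subgroup of a CAT(0) group.
\end{corollary}

\vskip0.2cm
\textbf{1.2. Beyond Morse subgroups:} A quasiconvex subgroup fails to be Morse when, for instance, it meets a flat along a line. For relatively hyperbolic groups, we show that any obstruction to convexity lies inside the peripheral subgroups.

\begin{mainthm}\label{B}
Let $G$ act geometrically on a CAT(0) space and be hyperbolic relative to $P_1,\dots,P_m$. For a quasiconvex subgroup $H\leq G$, TFAE:

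(1) $H$ is convex;

(2) $H\cap gP_ig^{-1}$ is convex for all $g\in G$ and all $i$.
\end{mainthm}

\begin{corollary}\label{c2}
Let $G$ act geometrically on a CAT(0) space with isolated flats. For a finitely generated subgroup $H\leq G$, TFAE:

(1) $H$ is undistorted;

(2) $H$ is quasiconvex;

(3) $H$ is convex.

\noindent In particular, every undistorted subgroup of $G$ is a CAT(0) group.
\end{corollary}

The equivalence of (1) and (2) is due to Hruska and Hruska-Kleiner \cite{hru,hk}. The new implication is $(2)\Rightarrow(3)$. Thus Question~\ref{q} is settled for all hyperbolic groups, for all groups with isolated flats, and for Morse subgroups of all CAT(0) groups. We do not settle it for an arbitrary quasiconvex subgroup of an arbitrary CAT(0) group (see Remark~\ref{flat}).

\vskip0.4cm
\textbf{1.3. Synchronization of distance functions:} Theorem~\ref{A} follows from a statement that involves no group.

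\begin{mainthm}\label{C}
Let $Y$ be a Morse subset of a CAT(0) space. If $Y$ has at most exponential growth, then its closed convex hull lies in a bounded neighborhood of $Y$.
\end{mainthm}

Separated sets in a pinched Hadamard manifold grow at most exponentially, so this recovers the hull estimate of Anderson and Bowditch. By the examples of \cite{hls}, the growth assumption cannot be dropped. For the proof we replace $Y$ by a net, and replace $d(\cdot,Y)$ by the average
$$F(x)=-\frac1s\ln\sum_{y\in Y}e^{-s\,d(x,y)}.$$
The sum is a Poincar\'e series, as in Patterson \cite{pat}. Along a geodesic, each distance $d(\cdot,y)$ changes at its own rate. At distance $D$ from $Y$, the CAT(0) inequality contributes convexity of order $1/D$ to $F$, while the variance of the rates works against it. We show in Theorem~\ref{sync} that the rates synchronize: their variance is $O(1/D^2)$. The table records the correspondence with \cite[Section 4]{hoz}. We borrow the strategy of that paper, and none of its theorems is needed.

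\begin{center}
\begin{tabularx}{\textwidth}{|l|X|X|}
\hline
 & \textbf{Anosov dynamics} & \textbf{CAT(0) geometry}\\ \hline\hline
coarse input & eventual expansion & Morse property\\ \hline
average & of norms, along an orbit & of distances, over $Y$\\ \hline
synchronization & derivative of the rate tends to $0$ & variance of the rates is $O(1/D^2)$\\ \hline
exact output & the norm is convex along the flow & $F^2$ is convex along geodesics far from $Y$\\ \hline
\end{tabularx}
\end{center}

\vskip0.2cm
\textbf{Organization:} Section~\ref{s2} collects the coarse geometry that we need. In Section~\ref{s3} we introduce strongly adapted distance functions and derive Theorems~\ref{A} and~\ref{C} from the synchronization theorem, which is proved in Section~\ref{s4}. Section~\ref{s5} treats relatively hyperbolic groups and contains the proof of Theorem~\ref{B}.

\section{Coarse convexity and gated sets}\label{s2}

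\begin{convention}
Throughout, $X$ is a CAT(0) space and $[x,y]$ is the geodesic from $x$ to $y$. Balls $B(x,r)$ and neighborhoods $N_r(Y)$ are closed. Subsets under consideration are non-empty, and a subset is {\em locally finite} if it meets each ball in a finite set. Actions are isometric. A {\em geometric} action is a proper cocompact action on a proper space.
\end{convention}

We use the following standard facts \cite[Chapters I.1, II.1--II.3]{bh}.

\begin{itemize}
\item[(F1)] The distance between two linearly parametrized geodesics is a convex function, and so is the distance to a convex set. In particular, if $d(x,x')\leq r$ and $d(y,y')\leq r$, then $[x,y]\subset N_r([x',y'])$.
\item[(F2)] If $c$ is a unit speed geodesic and $y\in X$, then $t\mapsto d(c(t),y)^2-t^2$ is convex.
\item[(F3)] If $y\neq c(0)$, the right derivative of $d(c(t),y)$ at $t=0$ is $-\cos\alpha$, where $\alpha$ is the Alexandrov angle between the forward part of $c$ and $[c(0),y]$. Alexandrov angles satisfy the triangle inequality and are at most the Euclidean comparison angles.
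\end{itemize}

\begin{definition}
A set $Y\subset X$ is {\em $K$-quasiconvex} if $[y,y']\subset N_K(Y)$ for all $y,y'\in Y$. It is {\em Morse} if for all $L\geq1$ and $L'\geq0$ there is $M$ such that every $(L,L')$-quasi-geodesic with endpoints in $Y$ lies in $N_M(Y)$.
\end{definition}

Both properties are unchanged when $Y$ is replaced by a set at finite Hausdorff distance. Morse sets are quasiconvex, and the converse holds if $X$ is Gromov hyperbolic. When $G$ acts geometrically on $X$, a subgroup is called quasiconvex or Morse if its orbits are. The Morse property is a quasi-isometry invariant, so it can also be read in a Cayley graph of $G$.

\begin{definition}
A set $Y\subset X$ has {\em growth rate $\kappa\geq0$} if
$$\#\big(Y\cap B(y,r)\big)\leq e^{\kappa(r+1)}\qquad\text{for all }y\in Y,\ r\geq0.$$
A set has {\em at most exponential growth} if it is at finite Hausdorff distance from a set with some growth rate.
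\end{definition}

\begin{lemma}\label{growth}
(1) If a group $\Gamma$ acts properly on a proper space $X$ and $\Gamma o$ is quasiconvex, then $\Gamma o$ has a growth rate.

(2) If $X$ is proper and $\mathrm{Isom}(X)$ is cocompact, then every subset of $X$ has at most exponential growth.
\end{lemma}

\begin{proof}
(1) Let $\Gamma o$ be $K$-quasiconvex. The set $S=\{g: d(o,go)\leq 2K+1\}$ is finite and contains $1$. Cut $[o,go]$ into pieces of length at most $1$ and choose an orbit point within $K$ of each cut point. This writes $g$ as a product of at most $d(o,go)+1$ elements of $S$. So $\ln|S|$ is a growth rate.

(2) There is $N$ such that each ball of radius $4/3$ is covered by $N$ balls of radius $1/3$. By induction, each ball of integer radius $n\geq1$ is covered by $N^n$ such balls. So a maximal $1$-separated subset of the given set has growth rate $\ln N$.
\end{proof}

The Morse property enters our argument only through the following condition.

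\begin{definition}
A locally finite set $Y\subset X$ is {\em $C$-gated} if, for every $x\in X$, every point $p\in Y$ nearest to $x$ and every $y\in Y$, the geodesic $[x,y]$ meets $B(p,C)$.
\end{definition}

In this situation, the triangle inequality gives
\begin{equation}\label{gate}
d(x,y)\geq d(x,p)+d(p,y)-2C.
\end{equation}
The next lemma is a form of the known fact that Morse sets in CAT(0) spaces are strongly contracting (Charney-Sultan \cite{cs}, Cashen \cite{cas}). We include a short proof in the spirit of theirs.

\begin{lemma}\label{morsegate}
Let $Y$ be locally finite, and suppose that every $(5,0)$-quasi-geodesic with endpoints in $Y$ lies in $N_M(Y)$. Then $Y$ is $2M$-gated.
\end{lemma}

\begin{proof}
Take $x,p,y$ as in the definition. Put $\sigma=[x,y]$ and $\rho=d(p,\sigma)\leq d(p,x)$. Let $z\in[p,x]$ be at distance $\rho/2$ from $p$. Since $p$ is nearest to $x$, we have $d(z,Y)=\rho/2$. Let $q\in\sigma$ be nearest to $z$ and put $\ell=d(z,q)\geq\rho/2$. The convex function $d(\cdot,\sigma)$ vanishes at $x$, so it does not increase along $[p,x]$. Hence $d(a,\sigma)\geq\ell$ for all $a\in[p,z]$.

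Consider the path $[p,z]\cup[z,q]\cup[q,y]$, and points $a\in[p,z]$, $b\in[z,q]$, $c\in[q,y]$.
\begin{itemize}
\item We have $d(a,b)\geq\ell-d(b,q)=d(z,b)$. So the subpath from $a$ to $b$ has length at most $d(a,b)+2d(z,b)\leq3d(a,b)$.
\item We have $d(b,c)\geq d(b,q)$. So the subpath from $b$ to $c$ has length at most $2d(b,q)+d(b,c)\leq3d(b,c)$.
\item We have $d(a,c)\geq\ell$, and the subpath from $a$ to $q$ has length at most $2\ell$. So the subpath from $a$ to $c$ has length at most $4\ell+d(a,c)\leq5d(a,c)$.
\end{itemize}
Parametrized by arc length, the path is therefore a $(5,0)$-quasi-geodesic with endpoints in $Y$. It contains $z$, so $\rho/2\leq M$.
\end{proof}

\section{Strongly adapted distance functions and convex cores}\label{s3}

An expanding norm is strongly adapted in the sense of \cite{hoz} when its expansion rate $r$ satisfies $r^2+r'>0$, where $r'$ is the derivative along the flow. This says that the length of a vector has positive second derivative in time. We make the corresponding definition for distance functions.

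\begin{definition}
A continuous function $\Phi:X\to[0,\infty)$ is a {\em strongly adapted distance function} for $Y\subset X$ if

(1) $\Phi-d(\cdot,Y)$ is bounded;

(2) $\Phi^2$ is convex;

(3) $\Phi$ is invariant under every isometry of $X$ preserving $Y$.
\end{definition}

The following is the technical core of the paper. It is part (3) of Theorem~\ref{sync}, and we postpone its proof to the next section.

\begin{proposition}\label{exist}
Every gated set with a growth rate admits a strongly adapted distance function.
\end{proposition}

\begin{corollary}\label{core}
Let $Y$ be a gated set with a growth rate. There are $R>0$ and a closed convex set $W$, invariant under every isometry preserving $Y$, such that $Y\subset W\subset N_R(Y)$.
\end{corollary}

\begin{proof}
If $\Phi$ is strongly adapted and $|\Phi-d(\cdot,Y)|\leq a$, take $W=\{\Phi\leq a\}$ and $R=2a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
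Let $Y'$ be a set with a growth rate, at Hausdorff distance $h<\infty$ from $Y$. It is locally finite and Morse, so it is gated by Lemma~\ref{morsegate}. Corollary~\ref{core} gives a convex set $W$ with $Y'\subset W\subset N_R(Y')$. Then $N_h(W)$ is closed and convex by (F1), contains $Y$, and lies in $N_{R+2h}(Y)$.
\end{proof}

Theorem~\ref{A} is a special case of the next statement, in which no cocompact ambient group is required.

\begin{theorem}\label{proper}
Let a group $\Gamma$ act properly on a proper CAT(0) space $X$, with Morse orbits. Then $\Gamma$ acts cocompactly on the closed convex hull of each orbit.
\end{theorem}

\begin{proof}
By Lemma~\ref{growth}(1) and Theorem~\ref{C}, the closed convex hull $Q$ of $\Gamma o$ lies in $N_R(\Gamma o)$ for some $R$. It is $\Gamma$-invariant and is covered by the translates of the compact set $Q\cap B(o,R)$.
\end{proof}

Since a convex subset of a CAT($\kappa$) space is CAT($\kappa$), the last assertion of Theorem~\ref{A} follows as well.

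\begin{proof}[Proof of Corollary~\ref{c1}]
Quasiconvex subgroups of hyperbolic groups are Morse. So are peripheral subgroups of finitely generated relatively hyperbolic groups \cite[Lemma 4.15]{ds}, and hyperbolically embedded subgroups of finitely generated groups \cite{sis}. Apply Theorem~\ref{A}.
\end{proof}

In singular spaces of negative curvature, the union of geodesics between limit points is commonly used as a substitute for the convex hull. We can now see that nothing is lost by this substitution.

\begin{corollary}\label{neg}
Let $X$ be a proper CAT($-1$) space.

(1) If a finitely generated group acts on $X$ so that an orbit map is a quasi-isometric embedding, then it acts geometrically on a closed convex subset of $X$.

(2) Suppose that $\mathrm{Isom}(X)$ is cocompact. Let $\Lambda\subset\partial X$ be closed with at least two points, and let $Y$ be the union of the geodesic lines with both ends in $\Lambda$. Then the closed convex hull of $Y$ is at finite Hausdorff distance from $Y$, and its limit set is $\Lambda$.
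\end{corollary}

\begin{proof}
In (1) the action is proper and its orbits are quasiconvex, hence Morse, so Theorem~\ref{proper} applies. In (2) the set $Y$ is quasiconvex with limit set $\Lambda$, so Lemma~\ref{growth}(2) and Theorem~\ref{C} apply.
\end{proof}

\begin{remark}
A hyperbolic group with no geometric CAT(0) action is constructed in the recent preprint \cite{oai}. By the above, such a group is not a Morse subgroup of any CAT(0) group, and it has no action with quasi-isometrically embedded orbits on any proper CAT($-1$) space.
\end{remark}

\section{Asymptotic synchronization of distance functions}\label{s4}

In this section $X$ is an arbitrary CAT(0) space, not assumed proper or complete. Fix a $C$-gated set $Y\subset X$ with growth rate $\kappa$, and put
$$s=\kappa+1,\qquad b=e^{2sC}\sum_{n\geq0}\big(1+(n+1)^2\big)e^{\kappa(n+2)-sn},\qquad T=2(s+3)b.$$
Note that $1\leq b<\infty$. Define
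$$Z(x)=\sum_{y\in Y}e^{-s\,d(x,y)},\qquad F(x)=-\frac1s\ln Z(x).$$
We will see that the series converges. For a fixed $x$, the weights $w_y=e^{-s\,d(x,y)}/Z(x)$ then form a probability measure on $Y$, and $\E$ denotes the mean with respect to it.

Let $c$ be a unit speed geodesic defined near $0$, with $c(0)=x\notin Y$. The {\em rate} $r_y\in[-1,1]$ of a point $y\in Y$ is the right derivative of $d(c(t),y)$ at $t=0$. We write
$$m=\E[r_y],\qquad V=\E[r_y^2]-m^2$$
for the mean and the variance of the rates.

\begin{theorem}\label{sync}
With this notation, the following hold.

(1) $F$ is $1$-Lipschitz and $d(\cdot,Y)-b\leq F\leq d(\cdot,Y)$.

(2) If $D=d(x,Y)>0$, then $V\leq b/D^2$ for every geodesic through $x$.

(3) $\Phi=\max\{F,T\}$ is a strongly adapted distance function for $Y$.
\end{theorem}

\begin{proof}
Fix $x$ and a point $p\in Y$ nearest to it. Write
$$D=d(x,p),\qquad u_y=d(x,y),\qquad \rho_y=d(p,y).$$
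We first show that the weights concentrate near $p$. By \eqref{gate},
$$e^{-su_y}\leq e^{-sD}\,e^{2sC}e^{-s\rho_y}.$$
At most $e^{\kappa(n+2)}$ points of $Y$ satisfy $n\leq\rho_y<n+1$. By the choice of $b$, this gives
$$\sum_{y\in Y}(1+\rho_y^2)\,e^{-su_y}\leq b\,e^{-sD}.$$
The term $y=p$ shows that $Z(x)\geq e^{-sD}$. Therefore
\begin{equation}\label{moments}
e^{-sD}\leq Z(x)\leq b\,e^{-sD},\qquad \E[\rho_y]\leq b,\qquad \E[\rho_y^2]\leq b.
\end{equation}
Since $(\ln b)/s\leq b$, we get $D-b\leq F(x)\leq D$. Moreover, $Z(x')\leq e^{s\,d(x,x')}Z(x)$ term by term, so $F$ is $1$-Lipschitz. This proves (1).

For (2), let $\alpha_y$ be the angle at $x$ between the forward part of $c$ and $[x,y]$. Let $\theta_y\in[0,\pi]$ be the Euclidean comparison angle at $x$ of the triangle $(x,p,y)$. By (F3), $r_y=-\cos\alpha_y$ and $|\alpha_y-\alpha_p|\leq\theta_y$. The law of cosines and $u_y\geq D$ give
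$$\rho_y^2=(u_y-D)^2+4u_yD\sin^2(\theta_y/2)\geq4D^2\sin^2(\theta_y/2).$$
Consequently,
$$|r_y-r_p|\leq2\sin\frac{|\alpha_y-\alpha_p|}2\leq2\sin\frac{\theta_y}2\leq\frac{\rho_y}D,$$
and \eqref{moments} yields $V\leq\E[(r_y-r_p)^2]\leq b/D^2$.

For (3), we need a second derivative of $F$. As $F\circ c$ may have corners, we compare it with a smooth function from below, in the manner of Calabi's barriers.

\begin{lemma}\label{barrier}
Suppose that $D\geq T$. There is a $C^2$ function $f$, defined near $0$, such that $f\leq F\circ c$, $f(0)=F(x)>0$ and
$$f'(0)^2+f(0)f''(0)\geq1-\frac{(s+3)b}{D}\geq\frac12.$$
\end{lemma}

\begin{proof}
By (F2), the function $d(c(t),y)^2-t^2$ is convex. Its right derivative at $0$ is $2u_yr_y$, so it lies above the line $u_y^2+2u_yr_yt$, for both signs of $t$. In other words,
$$d(c(t),y)\geq v_y(t):=\sqrt{u_y^2+2u_yr_yt+t^2}.$$
The function $v_y$ is the distance from a fixed point to a point moving along a line in the Euclidean plane. For $|t|\leq D/2$ it is smooth, with $v_y\geq u_y-D/2$, $|v_y'|\leq1$ and $0\leq v_y''\leq2/D$. Hence the series $\sum_ye^{-sv_y(t)}$ and its first two termwise derivatives converge uniformly on this interval. Define
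$$f(t)=-\frac1s\ln\sum_{y\in Y}e^{-sv_y(t)}.$$
Then $f$ is $C^2$, $f\leq F\circ c$, and $f(0)=F(x)\geq D-b>0$. Since $v_y'(0)=r_y$ and $v_y''(0)=(1-r_y^2)/u_y$, differentiation gives
\begin{equation}\label{second}
f'(0)=m,\qquad f''(0)=\E\Big[\frac{1-r_y^2}{u_y}\Big]-sV.
\end{equation}

From $u_y\leq D+\rho_y$ we get $1/u_y\geq1/D-\rho_y/D^2$. Put $\eta=\E[1-r_y^2]=1-m^2-V$, which lies in $[0,1]$. By \eqref{moments}, \eqref{second} and part (2),
$$f''(0)\geq\frac{\eta}{D}-\frac b{D^2}-\frac{sb}{D^2}.$$
Using $0<D-b\leq f(0)\leq D$, we obtain
$$f(0)f''(0)\geq\Big(1-\frac bD\Big)\eta-\frac{(s+1)b}{D}\geq\eta-\frac{(s+2)b}{D}.$$
Adding $f'(0)^2=m^2$ and using $V\leq b/D^2\leq b/D$ proves the lemma.
\end{proof}

We now finish the proof of (3). The function $\Phi$ is invariant under the isometries preserving $Y$, and $\Phi-d(\cdot,Y)$ is bounded by (1). Let $c$ be a unit speed geodesic segment and put $\varphi=(\Phi\circ c)^2$. We claim that near each interior parameter $t_0$ there is a $C^2$ function $\psi$ with
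$$\psi\leq\varphi,\qquad\psi(t_0)=\varphi(t_0),\qquad\psi''(t_0)\geq0.$$
If $F(c(t_0))\leq T$, take the constant $T^2$. Otherwise $d(c(t_0),Y)>T$ by (1), and we take $\psi(t)=f(t-t_0)^2$, where $f$ is given by Lemma~\ref{barrier} at $c(t_0)$.

Suppose that $\varphi$ is not convex. On some subinterval there is then an affine function $\lambda$ that agrees with $\varphi$ at the endpoints and is smaller than $\varphi$ somewhere inside. For small $\epsilon>0$, the function $\varphi-\lambda+\epsilon t^2$ attains its maximum over this subinterval at an interior point $t_0$. Then $\psi-\lambda+\epsilon t^2$ has a local maximum at $t_0$, so $\psi''(t_0)\leq-2\epsilon$. This contradiction shows that $\Phi^2$ is convex.
\end{proof}

This proves Proposition~\ref{exist}, and completes the proofs of Theorems~\ref{A} and~\ref{C}. The radius in Corollary~\ref{core} depends only on $C$ and $\kappa$.

\begin{remark}\label{flat}
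Quasiconvexity cannot replace the gate condition in Theorem~\ref{sync}. For $Y=\mathbb{Z}\times\{0\}\subset\mathbb{R}^2$, the weights spread over a window of width about $\sqrt D$. The two terms of $f''(0)$ in \eqref{second} then have the same order, and $F$ oscillates periodically along horizontal lines. In the next section we get around this when the flat directions are confined to peripheral subgroups.
\end{remark}

\section{Convex cores in relatively hyperbolic groups}\label{s5}

We prove Theorem~\ref{B} in two steps. First we enlarge the orbit of $H$ by the peripheral orbits along which it travels, and show that the result is gated. This is a {\em saturation} in the sense of Dru\c{t}u-Sapir \cite{ds}. Then we trim the resulting convex set inside each peripheral orbit.

Let $G$ act geometrically on $X$ and fix $o\in X$. We begin with a standard observation.

\begin{lemma}\label{inter}
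Let $H,L\leq G$, $a\in X$ and $r\geq0$. Then $N_r(Ho)\cap N_r(La)$ lies in a bounded neighborhood of $(H\cap L)o$.
\end{lemma}

\begin{proof}
If a point is within $r$ of both $ho$ and $la$, then $h^{-1}l$ lies in a fixed finite set, by properness. If $h^{-1}l=h'^{-1}l'$, then $h'h^{-1}=l'l^{-1}\in H\cap L$. So the elements $h$ that occur lie in finitely many cosets $(H\cap L)h$.
\end{proof}

Now let $G$ be hyperbolic relative to $P_1,\dots,P_m$. Let $\cA$ be the family of sets $A=gP_io$, indexed by the cosets $gP_i$, and write $G_A=gP_ig^{-1}$. Each ball meets only finitely many members of $\cA$. We use the following properties, which hold because $X$ is asymptotically tree-graded with respect to $\cA$.

\begin{theorem}[Dru\c{t}u-Sapir {\cite[Theorems 4.1, 5.1, Lemma 4.15, Section 8]{ds}}; see also {\cite[Section 4]{sw}}]\label{ds}
\mbox{}

(R1) For each $r$, the sets $N_r(A)\cap N_r(A')$ with $A\neq A'$ in $\cA$ have uniformly bounded diameter.

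(R2) Every $A\in\cA$ is Morse.

(R3) There is $\delta$ such that, for every geodesic triangle in $X$, either some point or some $A\in\cA$ is within distance $\delta$ of all three sides.
\end{theorem}

There are finitely many $G$-orbits in $\cA$. By (R2) and Lemma~\ref{morsegate}, we can therefore fix $C$ such that every $A\in\cA$ is $C$-gated and $C$-quasiconvex. For $z\in X$, let $\pi_A(z)$ be a chosen point of $A$ nearest to $z$.

\begin{lemma}\label{per}
Let $A\in\cA$ and $z\in X$.

(1) A geodesic that starts at $z$ and meets $N_r(A)$ passes within $C+r$ of $\pi_A(z)$.

(2) For $a,a'\in A$, we have $[z,a]\subset N_{2C}([z,a']\cup A)$.
\end{lemma}

\begin{proof}
(1) Let $w$ be a point of the geodesic within $r$ of some $a\in A$. Then $[z,a]$ passes within $C$ of $\pi_A(z)$, and $[z,a]\subset N_r([z,w])$ by (F1).

(2) Choose $q\in[z,a]$ and $q'\in[z,a']$ within $C$ of $\pi_A(z)$. By (F1), $[z,q]\subset N_{2C}([z,q'])$ and $[q,a]\subset N_C([\pi_A(z),a])\subset N_{2C}(A)$.
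\end{proof}

Let $H\leq G$ be a subgroup whose orbit $Y=Ho$ is $K$-quasiconvex. Define
$$H_A=H\cap G_A,\qquad\cA_H=\{A\in\cA: H_A\text{ is infinite}\},\qquad Y^+=Y\cup\bigcup_{A\in\cA_H}A.$$
The set $Y^+$ is $H$-invariant. It is contained in $Go$, so it has a growth rate by Lemma~\ref{growth}(1).

\begin{lemma}\label{fin}
Put $r_0=C+K+1$.

(1) Every $A\in\cA_H$ meets $N_{r_0}(Y)$. In particular, $\cA_H$ consists of finitely many $H$-orbits.

(2) For each $r$ there is $\beta(r)$ that bounds the diameters of all the sets $N_r(A)\cap N_r(A')$ with $A\neq A'$, and of all the sets $N_r(A)\cap N_r(Y)$ with $A\notin\cA_H$.

(3) Put $C_1=4C+r_0+K$. For any $p,y\in Y^+$, the geodesic $[p,y]$ lies in the $C_1$-neighborhood of the union of $Y$ and at most two members of $\cA_H$.
\end{lemma}

\begin{proof}
(1) Let $a=\pi_A(o)$ and $e=d(o,a)$. For $h\in H_A$ we have $ha\in A$, so $[o,ha]$ contains a point $z$ within $C$ of $a$. Let $z'$ divide $[o,ho]$ in the same ratio as $z$ divides $[o,ha]$. By (F1),
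$$d(z,z')\leq\frac{d(o,z)}{d(o,ha)}\,d(ha,ho)\leq\frac{(e+C)\,e}{d(o,ha)}.$$
As $H_A$ is infinite, we can choose $h$ so that this is at most $1$. Since $z'\in N_K(Y)$, we get $d(a,Y)\leq r_0$. Thus some $H$-translate of $A$ meets $B(o,r_0)$, and only finitely many members of $\cA$ do so.

(2) The first bound is (R1). For the second, the members of $\cA$ within $2r$ of $Y$ form finitely many $H$-orbits. For each of them with $H_A$ finite, the intersection is bounded by Lemma~\ref{inter}.

(3) If $p\in Y$, put $p'=p$. Otherwise $p$ lies in some $A_1\in\cA_H$, and we choose $p'\in A_1\cap N_{r_0}(Y)$. Define $y'$ and $A_2$ in the same way. Two applications of Lemma~\ref{per}(2) give $[p,y]\subset N_{4C}([p',y']\cup A_1\cup A_2)$, where undefined sets are omitted. Finally, $[p',y']\subset N_{r_0+K}(Y)$ by (F1).
\end{proof}

\begin{proposition}\label{sat}
The set $Y^+$ is gated.
\end{proposition}

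\begin{proof}
Let $p\in Y^+$ be nearest to $x$, and let $y\in Y^+$. We must bound $d(p,[x,y])$ independently of $x,p,y$. Every $w\in[x,p]$ satisfies $d(w,p)=d(w,Y^+)$. Therefore:
\begin{equation}\label{near}
\text{a point within $r$ of $[x,p]$ and within $r'$ of $Y^+$ is within $2r+r'$ of $p$.}
\end{equation}
Also, $[p,y]\subset N_{C_1}(Y^+)$ by Lemma~\ref{fin}(3). We apply (R3) to the triangle $(x,p,y)$.

If some point is within $\delta$ of all three sides, then it is within $3\delta+C_1$ of $p$ by \eqref{near}. So $d(p,[x,y])\leq4\delta+C_1$.

Otherwise, some $A\in\cA$ is within $\delta$ of all three sides. Put $\delta'=\delta+C$. By Lemma~\ref{per}(1), each side passes within $\delta'$ of the images under $\pi_A$ of both of its endpoints.

Suppose that $A\in\cA_H$. Then $\pi_A(x)$ lies in $Y^+$ and is within $\delta'$ of $[x,p]$, so it is within $2\delta'$ of $p$. It is also within $\delta'$ of $[x,y]$. So $d(p,[x,y])\leq3\delta'$.

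Suppose that $A\notin\cA_H$. The point $\pi_A(p)$ is within $\delta'$ of $[x,p]$ and of $[p,y]$, so it is within $3\delta'+C_1$ of $p$ by \eqref{near}. Let $\tau$ be a subsegment of $[p,y]$ whose endpoints are within $\delta'$ of $\pi_A(p)$ and $\pi_A(y)$, respectively. By (F1), $\tau\subset N_{\delta'+C}(A)$. Put $r=\max\{C_1,\delta'+C\}$. By Lemma~\ref{fin}(2) and (3), $\tau$ is covered by at most three sets of diameter at most $\beta(r)$, so its length is at most $3\beta(r)$. Hence $d(\pi_A(p),\pi_A(y))\leq3\beta(r)+2\delta'$. Since $[x,y]$ passes within $\delta'$ of $\pi_A(y)$, we conclude that
$$d(p,[x,y])\leq6\delta'+C_1+3\beta(r).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
$(1)\Rightarrow(2)$. The group $G_A$ is convex by Corollary~\ref{c1}, and an intersection of two convex subgroups is convex \cite{swe}. Indeed, the intersection of large neighborhoods of the two cores is a core for $H_A$, by Lemma~\ref{inter}.

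$(2)\Rightarrow(1)$. By Proposition~\ref{sat} and Corollary~\ref{core}, there is an $H$-invariant convex set $W$ with
$$Y^+\subset W\subset N_R(Y^+).$$
For each $A\in\cA_H$, choose a convex core $Q_A$ for $H_A$, in such a way that $Q_{hA}=hQ_A$ for $h\in H$. This is possible because $H_A$ is the stabilizer of $A$ in $H$. The functions $\phi_A=d(\cdot,Q_A)$ are convex.

\vskip0.2cm
{\em Claim. There is $L$ with the following property. If $A\in\cA_H$, $x\in N_{R+1}(A)$ and $\phi_A(x)\geq L$, then $x$ is at distance more than $R+1$ from $Y$ and from every other member of $\cA_H$.}
\vskip0.2cm

For each $r$, the function $\phi_A$ is bounded on $N_r(A)\cap N_r(Y)$ by Lemma~\ref{inter}. The bound is uniform in $A\in\cA_H$ by equivariance and Lemma~\ref{fin}(1). So it is enough to bound $d(x,Y)$ uniformly for $x\in N_{R+1}(A)\cap N_{R+1}(A')$, where $A\neq A'$ belong to $\cA_H$.

Choose $a\in A$ and $a'\in A'$ in $N_{r_0}(Y)$, and let $z=\pi_A(a')$. The geodesic $[a',a]$ lies in $N_{r_0+K}(Y)$ and passes within $C$ of $z$, so $d(z,Y)\leq C+r_0+K$. The geodesic $[a',x]$ lies in $N_{R+1+C}(A')$, and it passes within $R+1+C$ of $z$ by Lemma~\ref{per}(1). Hence $x$ and $z$ both lie in $N_r(A)\cap N_r(A')$, where $r=2(R+1+C)$. This gives $d(x,Y)\leq\beta(r)+C+r_0+K$ and proves the claim.

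Now define
$$U_A=\{x\in W\cap N_R(A):\phi_A(x)>L\},\qquad W'=W\setminus\bigcup_{A\in\cA_H}U_A.$$
The set $W'$ is $H$-invariant, and it contains $Y$ by the claim. Each of its points is either in $N_R(Y)$ or within $L$ of some $Q_A$. The sets $Q_A$ lie in a common bounded neighborhood of $Y$, again by Lemma~\ref{fin}(1). Thus $W'$ lies in a bounded neighborhood of $Y$.

It remains to show that $W'$ is convex. Let $c:[0,1]\to X$ be a geodesic with endpoints in $W'$. Its image lies in $W$. Suppose that $c(t_0)\in U_A$, and let $I$ be the component of $\{t:\phi_A(c(t))>L\}$ containing $t_0$. If $x\in U_A$, then by the claim every point of $B(x,1)$ is at distance more than $R$ from $Y$ and from the other members of $\cA_H$. Since $W\subset N_R(Y^+)$, it follows that $W\cap B(x,1)\subset N_R(A)$. So the set $\{t\in I:c(t)\in N_R(A)\}$ is non-empty, open and closed in $I$. Hence $c(\overline I)\subset N_R(A)$.

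At an endpoint of $\overline I$ other than $0$ or $1$, we have $\phi_A\circ c=L$. If $0$ or $1$ is an endpoint of $\overline I$, then its image lies in $W'\cap N_R(A)$, so $\phi_A\circ c\leq L$ there. Convexity of $\phi_A$ now gives $\phi_A(c(t_0))\leq L$, a contradiction. Therefore $W'$ is convex, and its closure is a convex core for $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c2}]
Convex subgroups are quasiconvex, and $(1)\Leftrightarrow(2)$ is proved in \cite{hru,hk}. By \cite{hk}, $G$ is hyperbolic relative to finitely generated virtually abelian subgroups. Every subgroup of a conjugate of one of these is finitely generated and virtually abelian. By the Flat Torus Theorem \cite[Corollary II.7.2]{bh}, it acts cocompactly on a flat (a point, if it is finite), so it is convex. Condition (2) of Theorem~\ref{B} thus holds for every subgroup $H$, and $(2)\Rightarrow(3)$ follows.
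\end{proof}

\begin{thebibliography}{99}\small
\bibitem{anc} A. Ancona, {\em Convexity at infinity and Brownian motion on manifolds with unbounded negative curvature}, Rev. Mat. Iberoamericana 10 (1994).
\bibitem{and} M. Anderson, {\em The Dirichlet problem at infinity for manifolds of negative curvature}, J. Differential Geom. 18 (1983).
\bibitem{bow} B. Bowditch, {\em Some results on the geometry of convex hulls in manifolds of pinched negative curvature}, Comment. Math. Helv. 69 (1994).
\bibitem{bh} M. Bridson and A. Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{cas} C. Cashen, {\em Morse subsets of CAT(0) spaces are strongly contracting}, Geom. Dedicata 204 (2020).
\bibitem{cs} R. Charney and H. Sultan, {\em Contracting boundaries of CAT(0) spaces}, J. Topol. 8 (2015).
\bibitem{ds} C. Dru\c{t}u and M. Sapir, {\em Tree-graded spaces and asymptotic cones of groups}, with an appendix by D. Osin and M. Sapir, Topology 44 (2005).
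\bibitem{gen} A. Genevois, {\em Hyperbolicities in CAT(0) cube complexes}, arXiv:1709.08843.
\bibitem{hag} F. Haglund, {\em Finite index subgroups of graph products}, Geom. Dedicata 135 (2008).
\bibitem{hps} M. Hirsch, C. Pugh and M. Shub, {\em Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{holmes} R. Holmes, {\em A formula for the spectral radius of an operator}, Amer. Math. Monthly 75 (1968).
\bibitem{hoz} S. Hozoori, {\em Strongly adapted contact geometry of Anosov 3-flows}, arXiv:2410.21208.
\bibitem{hru} G. C. Hruska, {\em Geometric invariants of spaces with isolated flats}, Topology 44 (2005).
\bibitem{hk} G. C. Hruska and B. Kleiner, {\em Hadamard spaces with isolated flats}, Geom. Topol. 9 (2005).
\bibitem{hr} G. C. Hruska and K. Ruane, {\em Connectedness properties and splittings of groups with isolated flats}, arXiv:1705.00784.
\bibitem{hls} C. Hummel, U. Lang and V. Schroeder, {\em Convex hulls in singular spaces of negative curvature}, Ann. Global Anal. Geom. 18 (2000).
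\bibitem{oai} OpenAI, {\em A hyperbolic group with no geometric CAT(0) action}, preprint, 2026, github.com/openai/math.
\bibitem{pat} S. J. Patterson, {\em The limit set of a Fuchsian group}, Acta Math. 136 (1976).
\bibitem{sw} M. Sageev and D. Wise, {\em Cores for quasiconvex actions}, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{sah1} J. Sahattchieve, {\em Quasiconvex subgroups of $F_m\times\mathbb{Z}^n$ are convex}, arXiv:1111.0081.
\bibitem{sah2} J. Sahattchieve, {\em Solutions to two open problems in geometric group theory}, arXiv:2505.07873.
\bibitem{sis} A. Sisto, {\em Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016).
\bibitem{swe} E. Swenson, {\em A cut point theorem for CAT(0) groups}, J. Differential Geom. 53 (1999).
\end{thebibliography}

\end{document}
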